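\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{On the square-root barrier for cliques in generalized Paley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a subset of $GF(p)$ whose differences are all $d$-th powers has $O(p^{1/2-c})$ elements. Here $d\geq 3$ is a fixed odd integer, $p\equiv 1 \pmod d$ is prime, and $c>0$ depends only on $d$. In particular, we obtain a power saving over the Hanson--Petridis bound for every cubic Paley graph of large prime order. Over an arbitrary field $GF(q)$ we show that the largest such set has size either $O(q^{1/2-c})$ or exactly $\sqrt q$. The proof rests on a functional equation relating character sums over linear forms to character sums over quadratic forms.
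\end{abstract}

\section{Introduction}

Let $q$ be a prime power, and let $d>1$ be a divisor of $q-1$ such that $-1$ is a $d$-th power in $GF(q)$. The last condition always holds for odd $d$. The \emph{generalized Paley graph} $GP(q,d)$ has vertex set $GF(q)$, and two distinct vertices are adjacent when they differ by a $d$-th power. We write $\omega(q,d)$ for its clique number. The cases $d=2$ and $d=3$ give the Paley graph and the cubic Paley graph.

Orthogonality of characters gives $\omega(q,d)\leq\sqrt q$. If $q$ is a square and $d\mid \sqrt q+1$, then the subfield of order $\sqrt q$ attains this bound. For a prime $p$ one expects $\omega(p,d)=p^{o(1)}$, but far less is known. Hanson and Petridis \cite{hp} showed by Stepanov's method that a clique $A$ in $GP(p,d)$ satisfies
\[ |A|(|A|-1)\leq (p-1)/d. \]
Di Benedetto, Solymosi and White \cite{dsw} derived the same inequality from a lower bound on the number of directions in a Cartesian product, and Yip \cite{y1,y3} extended these methods to other finite fields. For fixed $d$ all of these bounds have order $\sqrt q$. Lowering the exponent $1/2$ is a well-known problem, often called the square-root barrier; see \cite{ban,cl,y2}. We solve it for every odd $d$.

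\begin{theorem}\label{t1}
For every odd $d\geq 3$ there are constants $c,C>0$ such that, for every prime power $q\equiv 1\pmod d$, either
\[ \omega(q,d)\leq Cq^{1/2-c}\qquad\text{or}\qquad \omega(q,d)=\sqrt q. \]
\end{theorem}

The second alternative cannot occur over a prime field. Since a $d$-th power is also a $d'$-th power whenever $d'\mid d$, we obtain the following.

\begin{cor}
Suppose that $d$ is not a power of two. There are $c,C>0$ such that if $p\equiv1\pmod d$ is prime and all differences of $A\subset GF(p)$ are $d$-th powers, then $|A|\leq Cp^{1/2-c}$.
\end{cor}

For an odd square $q\equiv 1\pmod{2d}$, Yip \cite{y2} proved that $\omega(q,d)=\sqrt q$ if and only if $d\mid\sqrt q+1$. So the subfield is the only obstruction to a power saving.

\begin{cor}
Let $d\geq3$ be odd and let $q\equiv1\pmod{2d}$ be a prime power. Then $\omega(q,d)\leq Cq^{1/2-c}$, unless $q$ is a square and the subfield of order $\sqrt q$ is a clique.
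\end{cor}

Theorem~\ref{t1} also gives information about directions in a range where the counting bound of \cite{dsw} says nothing about cosets. The nonzero finite directions determined by $A\times A$ include $1$ and are closed under inversion. If all of them are cubes, then a dilate of $A$ is a clique in $GP(p,3)$. This proves the next statement.

\begin{cor}
There is a $c>0$ with the following property. If $p\equiv 1\pmod 3$ is a large prime and $A\subset GF(p)$ has at least $p^{1/2-c}$ elements, then $A\times A$ determines a direction in each of the three cosets of the nonzero cubes.
\end{cor}

Our method does not reach $d=2$, or any other power of two, and we do not compute $c$.

Here is an outline of the proof. Let $\alpha$ be a character of order $d$, and suppose that $A$ is a clique of size $q^{1/2-o(1)}$. We study the points $y$ at which $\alpha(y-a)$ and $\alpha^2(y-a)$ are both biased as $a$ runs over $A$. An identity proved in Section~2 shows that on such points the matrix $\alpha(y-z)$ is close to a matrix of small rank. In Section~3 we use the same identity again to show that the weakly biased points contribute little. In Section~4 this allows us to extend to $y=z$ an identity that was known only for $y\neq z$. The outcome is that the matrix is close to rank one, and then that there is a clique of size exactly $\sqrt q$.

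\section{Character sums over binary forms}

From now on $d\geq 3$ is odd and fixed. A \emph{character} is a multiplicative character $\chi$ of $GF(q)$ with $\chi^d$ trivial. We put $\chi(0)=0$, also for the trivial character. Note that $\chi(-1)=1$. The letters $\alpha,\beta,\gamma$ always denote characters of order exactly $d$. Squaring permutes these characters.

Let $X$ be the projective line over $GF(q)$, with a representative vector chosen for each point, and let $[x,y]$ be the determinant of two vectors. Let $X_r$ be a set of representatives for the nonzero binary forms of degree $r$ up to scalars. We identify $X$ with $X_1$ through $y\mapsto[y,\cdot\,]$. Put
\[ \chi(x,y)=\chi_x(y)=\chi([x,y]),\qquad \chi(f,x)=\chi(f(x))\qquad (x,y\in X,\ f\in X_r). \]
We give each element of $X_r$ the mass $q^{-r/2}$, and call this measure $\mu$. All integrals, norms and kernels of operators refer to $\mu$ and its products. Thus a set of $\sqrt q$ points of $X$ has measure $1$.

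Let $\chi_1,\dots,\chi_k$ be nontrivial characters with trivial product, and let $x_1,\dots,x_k\in X$. We will work with the sums
\begin{equation}\label{sum}
\int_{X_r}\prod_{i=1}^k\chi_i(f,x_i)\,df.
\end{equation}
Call the sum \emph{balanced} if $\prod_{i:\,x_i=x}\chi_i$ is trivial for every $x\in X$. We need three standard facts.
\begin{itemize}
\item A balanced sum is at most $q^{r/2}$.
\item An unbalanced sum with at most $r+1$ distinct points vanishes, because a form of degree $r$ takes independent values at $r+1$ points.
\item An unbalanced sum with $r=1$ has modulus at most $k-2$. This is Weil's bound \cite[Theorem 5.41]{ln}, applied after moving one of the unbalanced points to infinity.
\end{itemize}
In particular, the operator $U_\alpha\phi(y)=\int_X\alpha(x,y)\phi(x)\,dx$ is unitary on $L^2(X)$, with inverse $U_{\bar\alpha}$.

The next lemma is a form of the classical functional equation for Dirichlet $L$-functions over $GF(q)[T]$; see \cite{r}. We include the short proof.

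\begin{lemma}\label{fe}
If $x_1,\dots,x_k$ are distinct, $r,r'\geq0$ and $r+r'=k-2$, then
\[ \int_{X_r}\prod_i\chi_i(f,x_i)\,df=w\prod_{i<j}(\chi_i\chi_j)(x_i,x_j)\int_{X_{r'}}\prod_i\bar\chi_i(f,x_i)\,df. \]
Here $w=q^{-k/2}\prod_i\tau(\chi_i)$, where $\tau$ is the Gauss sum, so that $|w|=1$.
\end{lemma}

\begin{proof}
The vectors $(f(x_i))_i$, with $f$ a form of degree $r$, make up a subspace of $GF(q)^k$ of dimension $r+1$. Put $\pi_i=\prod_{j\neq i}[x_i,x_j]$. By Lagrange interpolation, the orthogonal subspace consists of the vectors $(g(x_i)/\pi_i)_i$ with $g$ a form of degree $r'$. The Fourier transform of $\chi_i$ is $\tau(\chi_i)\bar\chi_i$, so Poisson summation gives
\[ \sum_f\prod_i\chi_i(f(x_i))=q^{r+1-k}\prod_i\tau(\chi_i)\chi_i(\pi_i)\sum_g\prod_i\bar\chi_i(g(x_i)). \]
Now divide by $(q-1)q^{r/2}$.
\end{proof}

For $k=3$ this is the evaluation of a Jacobi sum, in the shape of a star--triangle relation:
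\begin{equation}\label{star}
U_{\chi''}(\chi_x\chi'_y)=w\,\bar\chi''(x,y)\,\bar\chi'_x\,\bar\chi_y\qquad (x\neq y,\ \chi\chi'\chi''=1).
\end{equation}
Both sides vanish at $x$ and at $y$. The case $k=4$ gives the following estimates.

\begin{lemma}\label{gram}
For a function $W$ on $X^2$ and $f\in X_2$, put
\[ W^{\chi,\chi'}(f)=\iint W(x,y)\chi(f,x)\chi'(f,y)\,dx\,dy. \]
Then $\|W^{\alpha,\alpha}\|_2^2\leq 2\|W\|_2^2+\|W\|_1^2$. If $W$ vanishes on the diagonal, then also
\[ \|W^{\alpha,\bar\alpha}\|_2^2\leq\|W\|_2^2+\|W\|_1^2\qquad\text{and}\qquad \|W^{\alpha^2,\alpha}\|_2^2\leq 5\|W\|_2^2. \]
\end{lemma}

\begin{proof}
Each squared norm is the integral of $W(x,y)\overline{W(x',y')}$ against a sum (\ref{sum}) with $r=2$ and $k=4$. The balanced quadruples have $(x',y')=(x,y)$, or in the first case possibly $(x',y')=(y,x)$. Each of these families contributes at most $\|W\|_2^2$. The other quadruples with a repeated point contribute nothing. For four distinct points the sum has modulus $1$, by Lemma~\ref{fe} with $r'=0$. This proves the first two bounds.

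In the third case, the sum at four distinct points equals
\[ w\,\alpha^3(x,y)\,\bar\alpha^3(x',y')\,\alpha(x,y')\,\bar\alpha(y,x'). \]
Taken on all quadruples, this expression is the kernel of an operator of norm at most $1$ on $L^2(X^2)$, since $U_\alpha\otimes U_{\bar\alpha}$ is unitary. To restrict it to distinct points we only have to remove the part where $x=x'$ or $y=y'$. By Schur's test that part has norm at most $2(q+1)/q\leq3$.
\end{proof}

For $\phi\in L^2(X)$ and $F\in L^2(X_2)$ define
\[ \widehat\phi(f)=\int_X\phi(x)\bar\alpha(f,x)\,dx,\qquad RF(y,z)=\int_{X_2}F(f)\bar\alpha(f,y)\bar\alpha(f,z)\,df. \]
The first bound of Lemma~\ref{gram} and its dual give, for every $B\subset X$,
\begin{equation}\label{hat}
\|\widehat\phi\|_4^4\leq 2\|\phi\|_2^4+\|\phi\|_1^4,\qquad \|RF\|_{L^2(B^2)}\leq(2+\mu(B))\|F\|_2.
\end{equation}
We also need two consequences of Weil's bound.

\begin{lemma}\label{four}
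For $B\subset X$ put $G_B(y,z)=\int_B\gamma(x,y)\bar\gamma(x,z)\,dx$. If $\mu(B)\leq1$, then $\iint_{X^2}|G_B|^4\leq 6$. If $1\leq m\leq q^{1/10}$ and $\mu(B),\mu(B')\leq m$, then $\iint_{B^2}|G_{B'}|^4\leq4m^3$.
\end{lemma}

\begin{proof}
The first integral equals $\int_{B^4}|\int_X\gamma_{x_1}\gamma_{x_2}\bar\gamma_{x_3}\bar\gamma_{x_4}|^2$. The balanced quadruples contribute at most $2$, and the others at most $4$.

For the second, write $G=G_{B'}$. The diagonal contributes at most $m^5q^{-1/2}\leq 1$. Let $I$ be the remaining integral, and let $W=|G|^2\overline G$ off the diagonal of $B^2$, with $W=0$ elsewhere. Unitarity gives $\iint_{B^2}|G|^2\leq m^2$, so $\|W\|_1^2\leq m^2I$. Also $\|W\|_2^2\leq m^2I$, as $|G|\leq m$. By Cauchy--Schwarz and Weil's bound,
\[ I^2=\left|\int_{B'}\iint W(y,z)\gamma(x,y)\bar\gamma(x,z)\,dy\,dz\,dx\right|^2\leq m\left(2\|W\|_1^2+q^{-1/2}\|W\|_2^2\right)\leq 3m^3I.\qedhere \]
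\end{proof}

Now let $A$ be a clique in $GP(q,d)$. We represent $a\in A$ by the vector $(a,1)$. Then $\mu(A)\leq1$, and $\chi(a,b)=1$ for distinct $a,b\in A$. The following identity is the heart of the proof. It is related in form to the Selberg character sums discussed in \cite{p}, but we need only Lemma~\ref{fe} with $k=5$.

\begin{lemma}\label{key}
There is a linear map $W\mapsto F_W$ from $L^2(A^2)$ to $L^2(X_2)$, with $\|F_W\|_2\leq3\|W\|_2$, such that for every $B\subset X$ the two functions
\[ \prod_{i<j}\bar\alpha^2(x_i,x_j)\iint_{A^2}W(a,b)\prod_{i=1}^3\alpha(x_i,a)\alpha(x_i,b)\,da\,db
\quad\text{and}\quad \int_{X_2}F_W(f)\prod_{i=1}^3\bar\alpha(f,x_i)\,df \]
of $(x_1,x_2,x_3)$ differ by $O\big(q^{-1/4}(1+\mu(B))^{3/2}\|W\|_\infty\big)$ in $L^2(B^3)$.
\end{lemma}

\begin{proof}
Let $w$ be the constant of Lemma~\ref{fe} for the characters $\alpha,\alpha,\alpha,\bar\alpha^2,\bar\alpha$. For $a\in A$ and $e\in X$ put
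\[ V(a,e)=w\,\bar\alpha^3(a,e)\int_AW(a,b)\alpha(b,e)\,db,\qquad F_W=V^{\alpha^2,\alpha}. \]
Then $V$ vanishes on the diagonal and $\|V\|_2\leq\|W\|_2$, so Lemma~\ref{gram} gives the bound on $F_W$. We may assume that $|W|\leq1$.

Suppose first that $x_1,x_2,x_3$ are distinct. Put $\Delta=\prod_{i<j}\bar\alpha^2(x_i,x_j)$ and
\[ S(a,e)=\int_{X_2}\alpha^2(f,a)\alpha(f,e)\prod_i\bar\alpha(f,x_i)\,df, \]
so that the second function in the statement is $\iint VS$. We have $S(a,e)=O(1)$ whenever $a\neq e$. If $e$ is not one of the $x_i$, this follows from Lemma~\ref{fe} and Weil's bound. If $e=x_i$, then $S$ differs from a vanishing sum only through the $q+1$ forms with $f(x_i)=0$.

Let $a\in A\setminus\{x_1,x_2,x_3\}$. By Lemma~\ref{fe},
\[ \Delta\prod_i\alpha(x_i,a)\cdot U_{\bar\alpha}\big(\alpha_{x_1}\alpha_{x_2}\alpha_{x_3}\bar\alpha^2_a\big)(e)=w\,\bar\alpha^3(a,e)S(a,e) \]
for all but four values of $e$, and at those values both sides are $O(1)$. Apply $U_\alpha$ and evaluate at $b\in A$ to get
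\[ \bar\alpha^2(a,b)\,\Delta\prod_i\alpha(x_i,a)\alpha(x_i,b)=w\int_X\alpha(b,e)\bar\alpha^3(a,e)S(a,e)\,de+O(q^{-1/2}). \]
We integrate this against $W(a,b)$. The factor $\bar\alpha^2(a,b)$ equals $1$ outside a set of measure at most $q^{-1/2}$. The omitted values $a=x_i$ contribute nothing to the first function. They contribute $O(q^{-1/4})$ to the second, because $\|V(a,\cdot)\|_1\leq\mu(X)^{1/2}\ll q^{1/4}$. So the two functions differ by $O(q^{-1/4})$ at distinct triples.

At the other triples the first function vanishes. If $x_1=x_2$, the second is
\[ \int_{X_2} F_W(f)\bar\alpha^2(f,x_1)\bar\alpha(f,x_3)\,df. \]
By the dual of the last bound in Lemma~\ref{gram}, this has norm $O(1)$ on $\{x_1\neq x_3\}\subset X^2$, and so it contributes $O(q^{-1/4})$ in $L^2(X^3)$. The same holds for the other pairs of indices. If $x_1=x_2=x_3$, then $S(a,e)=0$ for $a\neq e$, and the second function vanishes too.
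\end{proof}

\section{Rigid sets}

Throughout this section and the next, $q$ tends to infinity along a sequence, and $A$ is a clique in $GP(q,d)$ with
\[ \epsilon=\mu(A)=q^{-o(1)}. \]
Choose $t\to\infty$ with $t=q^{o(1)}$ and $\epsilon=t^{-o(1)}$, for instance $\log t=(\log q\cdot\log(2/\epsilon))^{1/2}$. A quantity is \emph{moderate} if it is $O(t^k)$ for some fixed $k$, and \emph{negligible} if it is $O(t^{-k})$ for every fixed $k$. A set is \emph{small} if its measure is moderate. For small $B$ and moderate $\|W\|_\infty$, the error in Lemma~\ref{key} is negligible. All sets and functions may depend on $q$. Hence an estimate proved for an arbitrary function in some class holds uniformly in that class, as we may take the worst function for each $q$.

For a function $H$ on a product of small sets, let $\|H\|_\pi$ be the least value of $\sum_i|\lambda_i|$ over all representations
\[ H(x_1,\dots,x_r)=\sum_i\lambda_i\,\xi_{i1}(x_1)\cdots\xi_{ir}(x_r),\qquad|\xi_{ij}|\leq1. \]
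We call $H$ \emph{smooth} if $\|H\|_\infty$ is moderate and, for every fixed $k$, there is an $H'$ with $\|H'\|_\pi$ moderate and $\|H-H'\|_2=O(t^{-k})$. The exponent in the bound for $\|H'\|_\pi$ may depend on $k$. A product of two smooth functions is smooth: write $HK-H'K'=(H-H')K+H'(K-K')$, and choose $K'$ after $H'$.

A small set $B\subset X$ is \emph{rigid} if $\gamma(y,a)$ is smooth on $B\times A$ for every $\gamma$. Subsets of rigid sets are rigid, and so is the union of two rigid sets. A small set $B$ is \emph{$\gamma$-visible} if there is an $H$ on $B\times A$, with $\|H\|_\pi$ moderate, such that
\[ \int_AH(y,a)\gamma(y,a)\,da=1\qquad\text{for all }y\in B. \]

A \emph{weight} is a function $\xi$ supported on $A$ with $|\xi|\leq1$. It satisfies $\|U_\gamma\xi\|_\infty\leq 1$ and $\|U_\gamma\xi\|_2\leq1$. Let the $\xi_i$ be weights, let $\lambda_i\geq0$ have moderate sum, and let $1/\delta$ be moderate. Then
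\begin{equation}\label{vis}
\{y\in X:\sigma(y)\geq\delta\}\text{ is small and $\gamma$-visible, where }\sigma=\Big(\sum_i\lambda_i|U_\gamma\xi_i|^2\Big)^{1/2}.
\end{equation}
Indeed, $\|\sigma\|_2$ is moderate, and we can take $H(y,a)=\sigma(y)^{-2}\sum_i\lambda_i\overline{U_\gamma\xi_i(y)}\,\xi_i(a)$.

We will twice use the elementary bounds
\begin{equation}\label{split}
\int_{|F|>\eta}|F|\leq\eta^{-1/3}\int|F|^{4/3},\qquad\int_{|F|\leq\eta}|F|^2\leq\eta^{2/3}\int|F|^{4/3}.
\end{equation}

\begin{lemma}\label{rigid}
A small set that is both $\alpha$-visible and $\alpha^2$-visible is rigid. If $B$ is rigid, then every $\gamma$ is smooth on $B\times B$.
\end{lemma}

\begin{proof}
Let $B$ be any small set. For a function $H(y,z,a,b,c)$ on $B^2\times A^3$ put
\[ \mathcal KH(y,z)=\bar\alpha^2(y,z)\iiint_{A^3}H\,\Theta\,da\,db\,dc,\qquad \Theta=\prod_{x=y,z}\alpha(x,a)\alpha(x,b)\bar\alpha^2(x,c). \]
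We claim that $\mathcal KH$ is smooth whenever $H$ is.

First let $H=\xi_1(a)\xi_2(b)\xi_3(c)$ be a product of weights. Use Lemma~\ref{key} at $(y,z,c)$ with $W=\xi_1\otimes\xi_2$, and integrate against $\xi_3(c)$. Up to a negligible error in $L^2(B^2)$ we get
\[ \mathcal KH=RF,\qquad\text{where }F=F_W\,\widehat{\xi_3}. \]
By H\"older's inequality and (\ref{hat}), $\|F\|_{4/3}\ll1$. Split $F$ at height $\eta$. By (\ref{split}) and (\ref{hat}), $RF$ is the sum of a function of $\pi$-norm $O(\eta^{-1/3})$ and a function of $L^2(B^2)$-norm $O(\eta^{1/3}(1+\mu(B)))$. These bounds are uniform in the weights, and they survive multiplication by bounded functions of $y$ and of $z$. Taking $\eta$ to be a large negative power of $t$, we see that $\mathcal KH$ is smooth whenever $\|H\|_\pi$ is moderate. The claim follows, because $\mathcal K$ increases neither the $L^2$ norm nor the supremum norm.

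Now let $H_1$ and $H_2$ witness the $\alpha$-visibility and $\alpha^2$-visibility of $B$. Apply the claim on $A\cup B$ to
\[ H=1_B(y)1_A(z)H_1(y,a)H_1(y,b)\overline{H_2(y,c)}. \]
On $B\times A$ we have $\mathcal KH=\bar\alpha^2(y,z)$ up to a negligible error, so $\bar\alpha^2$ is smooth there. Since $d$ is odd, every $\gamma$ is a power of $\bar\alpha^2$, and hence $B$ is rigid.

If $B$ is rigid, then $H=\overline\Theta$ is smooth, and $\mathcal KH=\epsilon^3\bar\alpha^2(y,z)$ up to a negligible error. The second assertion follows in the same way.
\end{proof}

We write $\|T\|_{S_r}$ for the $\ell^r$ norm of the singular values of an operator $T$. In the next two lemmas, $\gamma_y$ is restricted to whichever set is under discussion. The trivial bound in the first of them is $D\sqrt m$, and the saving of $\sqrt D$ is what we will exploit.

\begin{lemma}\label{square}
Let $m,D\geq1$ be moderate, let $B$ be rigid with $\mu(B)\leq m$, and let $P$ be an orthogonal projection of rank at most $D$ on $L^2(A)$. Define $T\colon L^2(B)\to L^2(A^2)$ by
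\[ T\phi=\int_B\phi(y)\,P\gamma_y\otimes P\gamma_y\,dy. \]
Then $\|T\|_{S_1}\ll\epsilon^{-2}\sqrt{mD}$.
\end{lemma}

\begin{proof}
Write $\gamma=\bar\alpha^2$. Since $B$ is rigid, there is a function
\[ W_y(a,b)=\sum_i\lambda_i\,\rho_i(y)W_i(a,b),\qquad|\rho_i|,|W_i|\leq1, \]
with $\sum|\lambda_i|$ moderate, that is within $1/D$ of $\bar\alpha(y,a)\bar\alpha(y,b)$ in $L^2(B\times A^2)$. Let $Z\colon L^2(B)\to L^2(X_2)$ have kernel $F_{W_y}(f)\bar\alpha(f,y)$. Then $\|Z\|_{S_2}\ll\sqrt m$. Moreover,
\[ Z\phi=\sum_i\lambda_iF_{W_i}\,\widehat{\rho_i\phi}, \]
so by (\ref{hat}) the norm $\|Z\phi\|_{4/3}$ is moderate, uniformly over unit vectors $\phi$.

Regard $R$ as a map into $L^2(A^2)$, where it has norm at most $3$. Apply Lemma~\ref{key} to each $W_i$ at the triple $(a_1,a_2,y)\in A^2\times B$. Up to a negligible error in $L^2$, the kernel of $RZ$ is
\[ \gamma(a_1,y)\gamma(a_2,y)\iint_{A^2}W_y(a,b)\alpha(y,a)\alpha(y,b)\,da\,db. \]
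The double integral is within $O(1/D)$ of $\epsilon^2$ in $L^2(B)$. Hence $\epsilon^2T$ and $T'=(P\otimes P)RZ$ differ by $O(1/D)$ in $S_2$. Their difference has rank at most $D^2$, so it is $O(1)$ in $S_1$.

Let $Q$ be the projection onto $(\ker T')^\perp$, and let $\{\phi_l\}$ be an orthonormal basis of that space. It has at most $D^2$ elements. Put $\Omega=\bigcup_l\{|Z\phi_l|>\eta\}$, with $\eta$ a large negative power of $t$. By (\ref{split}), $\Omega$ is small and $\|1_{\Omega^c}Z\phi_l\|_2\leq D^{-2}$ for all $l$. Thus $\|1_{\Omega^c}ZQ\|_{S_1}\leq1$, and since $T'=T'Q$,
\[ \|T'\|_{S_1}\leq3+\|(P\otimes P)R1_\Omega\|_{S_2}\|Z\|_{S_2}\ll1+\sqrt m\left(\int_\Omega\|P\bar\alpha(f,\cdot)\|_2^4\,df\right)^{1/2}. \]
Finally,
\[ \|P\bar\alpha(f,\cdot)\|_2^2=\iint_{A^2}P(a,b)\alpha(f,a)\bar\alpha(f,b)\,da\,db, \]
and the kernel of $P$ has $L^1$ and $L^2$ norms at most $\sqrt D$. The terms with $a=b$ contribute at most $Dq^{-1/2}$ for each $f$. By Lemma~\ref{gram}, the remaining terms have squared norm at most $2D$ in $L^2(X_2)$. So the integral over $\Omega$ is $O(D+\mu(\Omega)D^2/q)=O(D)$.
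\end{proof}

Unitarity bounds the sum over triangles in the next lemma by $1$. Lemma~\ref{square} lets us save a power of $m$.

\begin{lemma}\label{tri}
Let $m\geq1$ be moderate, let $B$ be rigid, and suppose that $\mu(B),\mu(B')\leq m$. Let $\phi$ be supported on $B$ with $|\phi|\leq m^{-1/2}$, and let $\psi$ be supported on $B'$ with $\|\psi\|_2\leq1$. Then for any characters $\gamma,\gamma',\gamma''$ of order $d$,
\[ \left|\int_A\int_B\int_{B'}\phi(y)\psi(z)\gamma(a,y)\gamma'(y,z)\gamma''(z,a)\,dz\,dy\,da\right|\ll\epsilon^{-1}m^{-1/72}. \]
\end{lemma}

\begin{proof}
Let $N\colon L^2(A)\to L^2(B')$ have kernel $\psi(z)\gamma''(z,a)$. Then $\|N\|_{S_2}\leq1$, so the $i$-th singular value of $N$ is at most $i^{-1/2}$. Put $D_1=m^{11/6}$ and $D_2=m^{13/6}$. Split the singular value decomposition as $N=N_1+N_2+N_3$, according to the ranges $i\leq D_1$, $D_1<i\leq D_2$ and $i>D_2$. The integral to be estimated is
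\[ \sum_{j=1}^3\int_B\phi\,b_j,\qquad\text{where }b_j(y)=\langle N_j\gamma_y,\bar\gamma'_y\rangle_{L^2(B')}. \]
Note that $\|\phi\|_2\leq1$. For $j=1,2$, let $P_j$ be the projection onto $(\ker N_j)^\perp$, which has rank at most $D_j$, and let $T_j$ be the corresponding operator from Lemma~\ref{square}. Clearly $\|T_j\|_{S_2}\leq\sqrt m$. Dropping the projections can only increase the $S_4$ norm, so Lemma~\ref{four} gives $\|T_j\|_{S_4}^4\leq\iint|G_A|^4\leq6$.

For $j=1$, we integrate over $y$ first, and use $N_1=N_1P_1$, Cauchy--Schwarz and the unitarity of $U_{\gamma'}$. We obtain
\begin{align*}
\left|\int_B\phi\,b_1\right|^2&\leq m^{-1}\int_B\|P_1\gamma_y\|_2^2\,dy\leq m^{-1/2}\|T_1\|_{S_2}\leq m^{-1/2}\|T_1\|_{S_1}^{1/3}\|T_1\|_{S_4}^{2/3}\\
&\ll\epsilon^{-2/3}m^{-1/2}(mD_1)^{1/6}=\epsilon^{-2/3}m^{-1/36}.
\end{align*}

For $j=2$, define $Y\colon L^2(B)\to L^2(B'\times B')$ by $Y\rho=\int_B\rho(y)\,\bar\gamma'_y\otimes\bar\gamma'_y\,dy$. By Lemma~\ref{four}, $\|Y\|_{S_4}^4\leq4m^3$. The kernel of $Y^*(N_2\otimes N_2)T_2$ takes the value $b_2(y)^2$ at $(y,y)$, and the $L^1$ norm of the diagonal of a kernel is at most its $S_1$ norm. Also, $N_2\otimes N_2$ has operator norm at most $D_1^{-1}$. H\"older's inequality for singular values now gives
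\begin{align*}
\int_B|b_2|^2&\leq\|Y\|_{S_4}D_1^{-1}\|T_2\|_{S_{4/3}}\leq\|Y\|_{S_4}D_1^{-1}\|T_2\|_{S_1}^{1/2}\|T_2\|_{S_2}^{1/2}\\
&\ll\epsilon^{-1}m^{5/4}D_1^{-1}D_2^{1/4}=\epsilon^{-1}m^{-1/24}.
\end{align*}

For $j=3$, we have $|b_3|^2\leq m/D_2$, and so $\int_B|b_3|^2\leq m^{-1/6}$. The three estimates together prove the lemma.
\end{proof}

We deduce that the small values of $U_\alpha\xi$ carry little mass on a rigid set, however large the exponent in the bound for its measure.

\begin{lemma}\label{tail}
Let $\xi$ be a weight, and let $0<\eta\leq1$ with $1/\eta$ moderate. If $B$ is rigid and $|U_\alpha\xi|\leq\eta$ on $B$, then
\[ \int_B|U_\alpha\xi|^2\leq t^{o(1)}\eta^{1/36}. \]
\end{lemma}

\begin{proof}
Put $u=U_\alpha\xi$ and $v=U_{\alpha^2}\xi$. On $X\times A$ define
\[ K(y,a)=u(y)\bar\alpha^2(y,a),\qquad K'(z,a)=v(z)\bar\alpha(z,a). \]
Both have $L^2$ norm at most $1$. By (\ref{star}), $U_\alpha(\alpha_b\bar\alpha^2_a)=w\,\alpha^2_b\bar\alpha_a$ for distinct $a,b\in A$, where $w$ is the constant for $\alpha,\alpha,\bar\alpha^2$. Integrate against $\xi(b)$, and estimate the term $b=a$ trivially. With $U_\alpha$ acting on the first variable, we get
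\begin{equation}\label{KK}
\|U_\alpha K-wK'\|_2\ll q^{-1/4}.
\end{equation}
Hence $\|1_BK\|_2^2=|\langle U_\alpha(1_BK),K'\rangle|+O(\eta)$.

We next restrict $K'$ to a rigid set. Since $B$ is rigid, $1_BK$ is within $\eta$ in $L^2$ of a function $H=\sum_i\lambda_i\rho_i(y)\xi_i(a)$. Here $|\rho_i|\leq1_B$, the $\xi_i$ are weights, and $L=\sum|\lambda_i|$ is moderate. Let $\sigma=(\sum|\lambda_i||U_\alpha\xi_i|^2)^{1/2}$, let $\delta$ be a large negative power of $t$, and put
\[ B'=\{z\in X:\sigma(z)\geq\delta,\ |v(z)|\geq\delta\}. \]
This set is rigid, by (\ref{vis}) and Lemma~\ref{rigid}. For its complement $E$ we have
\[ |\langle U_\alpha H,1_EK'\rangle|=\Big|\sum_i\lambda_i\int_E(U_\alpha\rho_i)\,\bar v\,U_\alpha\xi_i\Big|\leq\sqrt{L\mu(B)}\,\|1_Ev\sigma\|_2\leq\sqrt{L\mu(B)}\,\delta\,(1+\sqrt L). \]
For a suitable $\delta$ this is at most $\eta$. We may also discard the points of $B$ where $|u|<\delta$, at a cost of $\delta\mu(B)^{1/2}\leq\eta$.

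Divide the rest of $B$ into the sets $B_i$ where $2^{-i-1}<|u|\leq2^{-i}$, and divide $B'$ into sets $B'_j$ in the same way using $|v|$. There are $O(\log t)$ sets of each kind, and
\[ \|1_BK\|_2^2\leq\sum_{i,j}\big|\langle U_\alpha(1_{B_i}K),1_{B'_j}K'\rangle\big|+O(\eta). \]
Fix $i$ and $j$ with $B_i$ nonempty, and put $m=4^{\max\{i,j\}+1}$. Then $m\geq\eta^{-2}$, and both $B_i$ and $B'_j$ have measure at most $m$. On the set with the larger index, the corresponding function $u$ or $v$ is at most $2m^{-1/2}$ in modulus. Both sets are rigid, so Lemma~\ref{tri} bounds the term by $O(\epsilon^{-1}\eta^{1/36})$. Since $\|1_BK\|_2^2\geq(\epsilon-q^{-1/2})\int_B|u|^2$, the lemma follows.
\end{proof}

\section{Cliques in generalized Paley graphs}

Fix $\alpha$, and put $u=U_\alpha1_A$ and $v=U_{\alpha^2}1_A$. For a weight $\xi$ define
\[ g_\xi=\bar v\,U_\alpha\xi,\qquad h_\xi=\bar u\,U_{\alpha^2}\xi. \]
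For $\xi=1_A$ we simply write $g=u\bar v$ and $h=\bar g$. Integrating (\ref{KK}) over $a\in A$ gives
\begin{equation}\label{gh}
\|U_\alpha g_\xi-wh_\xi\|_2\ll q^{-1/4}.
\end{equation}

Let $F$ be any of $g_\xi,h_\xi,g,h$. Then $\|F\|_1\leq 1$ and $\|F\|_\infty\leq1$. For fixed $r>0$, let $F^{(r)}$ be equal to $F$ where $|F|>t^{-r}$, and zero elsewhere. Its support is rigid, by (\ref{vis}) and Lemma~\ref{rigid}. For all fixed $r'>r$ we have
\begin{equation}\label{trunc}
\|F-F^{(r)}\|_2\leq t^{-r/2},\qquad\|F^{(r')}-F^{(r)}\|_1\leq t^{-r/144+o(1)}.
\end{equation}
The first bound is immediate. For the second, note that $F^{(r')}-F^{(r)}$ has rigid support, at each point of which one of the two factors of $F$ is at most $t^{-r/2}$ in modulus. Now use Cauchy--Schwarz and Lemma~\ref{tail}, for $\alpha$ or for $\alpha^2$. It is essential that the exponent in (\ref{trunc}) does not depend on $r'$.

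\begin{lemma}\label{diag}
If $B$ is rigid and $\xi$ is a weight, then $\int_B|gh_\xi-hg_\xi|$ is negligible.
\end{lemma}

\begin{proof}
Choose $\beta$ with $\beta^2=\alpha$, and put
\[ \Phi_F(y,z)=\int_XF\beta_y\beta_z,\qquad\Phi'_F(y,z)=\int_XF\bar\beta_y\bar\beta_z,\qquad\Psi=\Phi_{g_\xi}\Phi'_h-\Phi_g\Phi'_{h_\xi}. \]
Both $\Phi_F$ and $\Phi'_F$ are bounded by $\|F\|_1$, and by unitarity they have norm at most $\mu(B)^{1/2}\|F\|_2$ in $L^2(B^2)$. For $y\neq z$, identity (\ref{star}) gives
\[ \Phi_F(y,z)=\int_XU_\alpha F\cdot U_{\bar\alpha}(\beta_y\beta_z)=w'\alpha(y,z)\Phi'_{U_\alpha F}(y,z), \]
with a constant $w'$ of modulus $1$. The diagonal of $B^2$ has negligible measure, so (\ref{gh}) shows that $\|\Psi\|_{L^2(B^2)}$ is negligible. On the diagonal we have $\Phi_F(y,y)=U_\alpha F(y)$ and $\Phi'_F(y,y)=U_{\bar\alpha}F(y)$. So by (\ref{gh}) again, $\Psi(y,y)$ equals $gh_\xi-hg_\xi$ up to a negligible error in $L^1(X)$. It remains to show that $\int_B|\Psi(y,y)|\,dy$ is negligible.

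Fix $r$, and define $\Psi_r$ like $\Psi$, with each of the four functions $F$ replaced by $F^{(r)}$. Then
\[ \Psi_r(y,z)=\iint\phi_r(x,x')\,\theta_{xx'}(y)\theta_{xx'}(z)\,dx\,dx', \]
where $\theta_{xx'}=\beta_x\bar\beta_{x'}$ and $\phi_r=g_\xi^{(r)}\otimes h^{(r)}-g^{(r)}\otimes h_\xi^{(r)}$. There is a rigid set $E\supset B$ such that $\phi_r$ is supported on $E^2$. By Lemma~\ref{rigid}, $\theta_{xx'}(y)$ is smooth on $E^2\times B$. A kernel of moderate $\pi$-norm on small sets has moderate $S_1$ norm, so it can be approximated in $L^2$, to within any fixed power of $1/t$, by a kernel of moderate rank. Hence there is an orthogonal projection $P$ on $L^2(B)$, of moderate rank $D$, such that
\[ \iint_{E^2}\|\theta_{xx'}-P\theta_{xx'}\|_{L^2(B)}^2\,dx\,dx'\leq t^{-2r}. \]

Choose $\rho$ of modulus $1$ with $\rho(y)\Psi(y,y)\geq0$. For a kernel $K$ on $B^2$ put
\[ \Lambda(K)=\iint_{B^2}\rho(y)P(y,z)K(y,z)\,dy\,dz. \]
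Then $|\Lambda(K)|\leq\sqrt D\,\|K\|_2$. Also $\Lambda(\theta\otimes\theta)=\int_B\rho\,\theta\,P\theta$, which is at most $\mu(B)$ in modulus when $|\theta|\leq1$. For every fixed $r'>r$, these facts and (\ref{trunc}) give
\begin{align*}
\int_B|\Psi(y,y)-\Psi_r(y,y)|\,dy&\ll t^{-r/2},\\
\Big|\int_B\rho(y)\Psi_r(y,y)\,dy-\Lambda(\Psi_r)\Big|&\leq\|\phi_r\|_2\,\mu(B)^{1/2}t^{-r}\leq2\mu(B)^{1/2}t^{-r},\\
|\Lambda(\Psi_r)-\Lambda(\Psi_{r'})|&\leq\mu(B)\|\phi_r-\phi_{r'}\|_1\leq\mu(B)\,t^{-r/144+o(1)},\\
|\Lambda(\Psi_{r'})-\Lambda(\Psi)|&\ll\sqrt{D\mu(B)}\;t^{-r'/2}.
\end{align*}
Moreover, $\Lambda(\Psi)$ is negligible. Since $D$ does not depend on $r'$, we can choose $r'$ so that the last line is $O(t^{-r})$. Adding up, we find that
\[ \int_B|\Psi(y,y)|\,dy\leq(1+\mu(B))\,t^{-r/144+o(1)}. \]
As $r$ was arbitrary, the integral is negligible.
\end{proof}

The last lemma turns approximate cliques into exact ones. It does not involve $A$, and it holds for any choice of representative vectors.

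\begin{lemma}\label{exact}
Suppose that $B\subset X$ has measure $1+o(1)$, and that $\beta(a,b)=1$ for all $(a,b)\in B^2$ outside a set of measure $o(1)$. Let $y,z\in X$ be distinct, and put $G=\int_B\beta_y\beta_z$. If $|G|\geq1/3$, then
\[ \beta^2(y,z)=G/\overline G+o(1), \]
uniformly in $y$ and $z$.
\end{lemma}

\begin{proof}
For distinct $y,z,a,b$, Lemma~\ref{fe} gives
\[ \int_X\beta_y\beta_z\bar\beta_a\bar\beta_b=\beta^2(y,z)\bar\beta^2(a,b)\int_X\bar\beta_y\bar\beta_z\beta_a\beta_b, \]
because $\tau(\beta)\tau(\bar\beta)=q$. We integrate over $(a,b)\in B^2$. By Weil's bound the exceptional pairs contribute $o(1)$; the two balanced pairs contribute only $O(q^{-1/2})$. Thus $I=\int_X\beta_y\beta_z(U_{\bar\beta}1_B)^2$ satisfies $I=\beta^2(y,z)\bar I+o(1)$. Since $\langle U_{\bar\beta}1_B,1_B\rangle=1+o(1)$, unitarity gives $\|U_{\bar\beta}1_B-1_B\|_2=o(1)$. Hence $I=G+o(1)$.
\end{proof}

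\begin{proof}[Proof of Theorem~\ref{t1}]
If the theorem fails for $d$, then there is a sequence $q\to\infty$ along which $\omega(q,d)\geq q^{1/2-o(1)}$ and $\omega(q,d)\neq\sqrt q$. Let $A$ be a largest clique, so that all of the above applies. We will construct a clique of size $\sqrt q$ for every large $q$ in the sequence.

Let $B=\{|g|>1/t\}$, which is rigid. We have
\[ gh_\xi-hg_\xi=\bar u\bar v\int_AJ(\cdot,a)\xi(a)\,da,\qquad\text{where }J(y,a)=u(y)\alpha^2(y,a)-v(y)\alpha(y,a). \]
Since $|uv|>1/t$ on $B$, Lemma~\ref{diag} shows that $J$ has negligible inner product with every function of moderate $\pi$-norm on $B\times A$. But $J$ is itself smooth, so $\|J\|_{L^2(B\times A)}$ is negligible. On $B$ we also have $|u|>1/t$. Let $\zeta(y)$ be a $d$-th root of unity nearest to $v(y)/u(y)$. It follows that $\alpha(y,a)-\zeta(y)$ is negligible in $L^2(B\times A)$. Therefore
\begin{equation}\label{uv}
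u=\epsilon\zeta\quad\text{and}\quad v=\epsilon\zeta^2,\qquad\text{up to negligible errors in }L^2(B).
\end{equation}

We can now find the measure of $B$. On $A$ we have $h=(\epsilon-q^{-1/2})^2$, so (\ref{gh}) gives
\[ \int_Xu^2\bar v=\int_AU_\alpha g=w\epsilon^3+O(q^{-1/4}). \]
At each point outside $B$, one of $|u|,|v|$ is at most $t^{-1/2}$. So these points contribute at most $2t^{-1/2}=o(\epsilon^3)$ to the left side. By (\ref{uv}), the points of $B$ contribute $\epsilon^3(\mu(B)+o(1))$. Hence $\mu(B)=w+o(1)$. As $|w|=1$, both $\mu(B)$ and $w$ tend to $1$.

By (\ref{trunc}) and (\ref{uv}), $\epsilon^{-2}g=\bar\zeta1_B+o(1)$ in $L^2(X)$. Together with (\ref{gh}) and $h=\bar g$, this gives
\[ \iint_{B^2}\alpha(y,z)\bar\zeta(y)\bar\zeta(z)\,dy\,dz=1+o(1). \]
We have no further use for $A$, and we rescale the representatives of the points of $B$ to absorb the factors $\bar\zeta$. Then $\alpha(y,z)=1$ on $B^2$ outside a set of measure $o(1)$. After deleting a subset of measure $o(1)$ from $B$, we have $\int_B\alpha_y\alpha_z=1+o(1)$ uniformly for $y,z\in B$. By Lemma~\ref{exact}, $\alpha^2(y,z)=1+o(1)$ for all distinct $y,z\in B$. These are $d$-th roots of unity and $d$ is odd, so for large $q$ we get
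\begin{equation}\label{cl}
\alpha(y,z)=1\qquad\text{for all distinct }y,z\in B.
\end{equation}

Add points to $B$, choosing their representatives freely, for as long as (\ref{cl}) can be maintained. Write $|B|=n+1$, so that $n\geq(1-o(1))\sqrt q$. Put $S_\gamma(x)=\sum_{z\in B}\gamma(x,z)$, which equals $n$ on $B$. Orthogonality and (\ref{star}) give
\[ \sum_{x\notin B}|S_\alpha(x)|^2=(n+1)(q-n^2),\qquad\sum_{x\notin B}S_\alpha(x)^2\,\overline{S_{\alpha^2}(x)}=(n+1)\big(w\sqrt q\,n(n-1)+q-n^3\big). \]
The first identity shows that $n\leq\sqrt q$. Since $n^3\geq q$, the second sum has modulus at least $(n+1)(\sqrt q-n)(n^2+\sqrt q)$. So if $n<\sqrt q$, there is a point $y\notin B$ with
\[ |S_{\alpha^2}(y)|\geq\frac{n^2+\sqrt q}{\sqrt q+n}=\left(\tfrac12+o(1)\right)\sqrt q. \]
Apply Lemma~\ref{exact} with $\beta=\alpha^2$ and $z\in B$. Here $G=q^{-1/2}S_{\alpha^2}(y)+O(q^{-1/2})$ for every such $z$. It follows that $\alpha^4(y,z)$, and hence $\alpha(y,z)$, is the same for all $z\in B$. After rescaling its representative, we could add $y$ to $B$, contrary to maximality. Therefore $n=\sqrt q$.

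Finally, take distinct $x_0,x_1\in B$, and send each $y\in B\setminus\{x_0\}$ to $[y,x_1]/[y,x_0]\in GF(q)$. The images of distinct points $y$ and $z$ differ by
\[ \pm\frac{[y,z][x_0,x_1]}{[y,x_0][z,x_0]}, \]
which is a nonzero $d$-th power by (\ref{cl}). We have found a clique of size $\sqrt q$ in $GP(q,d)$, a contradiction.
\end{proof}

\section{Concluding remarks}

The restriction on $d$ has two sources. For the quadratic character, every factor $(\chi_i\chi_j)(x_i,x_j)$ in Lemma~\ref{fe} is trivial, and these factors are what the whole argument feeds on. So we obtain nothing for the Paley graph itself. For $d=4$ the factors are present, but the proof of Lemma~\ref{rigid} shows only that $\alpha^2$ is smooth, and $\alpha$ is no longer a power of $\alpha^2$. A power saving for $d=4$ would settle all remaining $d\geq3$ over prime fields.

The hypothesis that $A$ is a clique is also used in an essential way. We obtain no estimate for double character sums over two arbitrary sets of size below $\sqrt p$.

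Any value of $c$ extracted from our proof would be very small. Over general fields there is a limit to what can be true. If $r\equiv1\pmod3$ is a prime power, then $GF(r)$ is a clique in $GP(r^3,3)$, and so $c\leq1/6$ in Theorem~\ref{t1} when $d=3$. It would be interesting to know whether subfields determine the correct exponent.

\end{document}
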